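\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[all]{xy}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\id}{{\rm id}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\MSO}{\operatorname{MSO}}
\newcommand{\BSO}{\operatorname{BSO}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\HZ}{{\rm H}\Z}
\newcommand{\RP}{\R{\rm P}}
\newcommand{\CP}{\C{\rm P}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\NN}{\mathfrak{N}}

\begin{document}
\title{Positive scalar curvature for finite $2$-groups via inessential homology}
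\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite $2$-group. We prove that every closed connected manifold of sufficiently large dimension with fundamental group $G$ and non-spin universal cover admits a metric of positive scalar curvature. The same holds for all finite groups whose Sylow subgroups of odd order are abelian. For these groups this settles the totally non-spin case of the Gromov-Lawson-Rosenberg conjecture in all but finitely many dimensions.

The proof splits off the homology classes that come from smaller isotropy groups. The remaining classes, including Toda brackets, are represented by manifolds glued from bundles of real projective spaces and other fibres of positive scalar curvature.
\end{abstract}

\maketitle

\section{Overview} \label{intro}

Gromov and Lawson \cite{GL} showed that simply connected closed non-spin manifolds of dimension at least five carry Riemannian metrics of positive scalar curvature. Call a connected manifold {\em totally non-spin} if its universal cover is not spin. The Gromov-Lawson-Rosenberg conjecture for finite groups, in its totally non-spin form, asserts that the same conclusion holds for totally non-spin manifolds with finite fundamental group, see \cite[Conjecture 1.9]{St22}. By the transfer argument of Kwasik and Schultz \cite{KS} this is a question about $p$-groups.

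Progress has been made one family of groups at a time. There are results for groups with periodic cohomology \cite{KS, BGS}. Elementary abelian $2$-groups were treated by Botvinnik-Rosenberg \cite{BR1, BR2} and Joachim \cite{Jo}. For odd $p$, Hanke proved the conjecture for atoral manifolds whose fundamental groups are elementary abelian \cite{Ha16} or abelian \cite{Ha21}. The latter result solves \cite[Problem 5.11]{BR1} for odd $p$. To our knowledge, no result covering all large dimensions was available even for $\Z/4 \times \Z/4$.

The difficulty is visible in the K\"unneth sequence
\begin{multline*}
0 \to \big(\HH_*(B\Z/4) \otimes \HH_*(BG)\big)_d \to \HH_d(B\Z/4 \times BG) \to \\ \to \Tor\big(\HH_*(B\Z/4), \HH_*(BG)\big)_{d-1} \to 0 .
\end{multline*}
A product with a lens space of dimension at least three has positive scalar curvature, whatever the second factor is. Elements of the torsion product lift to Toda brackets, and the known constructions of metrics on these require positive scalar curvature on both entries, see \cite[Section 1]{Ha21}. At odd primes one can avoid the problem, because few Toda brackets are represented by smooth manifolds. At the prime $2$ every integral homology class is represented by a smooth manifold, so all of them have to be dealt with. We do this for arbitrary finite groups.

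\begin{thm} \label{main}
Let $G$ be a finite group whose Sylow subgroups of odd order are abelian, for example a finite $2$-group. There is a number $d_0(G)$ such that every closed totally non-spin manifold of dimension at least $d_0(G)$ with fundamental group $G$ admits a Riemannian metric of positive scalar curvature.
\end{thm}

The manifold need not be orientable. Besides $2$-groups, the theorem covers all finite abelian groups, the dihedral groups and the groups ${\rm PSL}_2(\F_q)$. The hypothesis on the odd Sylow subgroups is needed only in order to quote \cite{Ha21}. What we prove is that the prime $2$ plays no role in large dimensions.

\begin{thm} \label{sylow}
For every finite group $G$ there is a number $d_1(G)$ with the following property. A closed totally non-spin manifold of dimension at least $d_1(G)$ with fundamental group $G$ admits a metric of positive scalar curvature if and only if its coverings associated with the Sylow subgroups of odd order do.
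\end{thm}

Our strategy is taken from Hanke's computation of the bordism of elementary abelian groups \cite{Ha16}. He separates the {\em inessential} classes, which come from proper subgroups, from a part generated by products of lens spaces, and he describes the outcome by a tensor product of small chain complexes. We carry out both steps for torus actions with finite isotropy groups. A product of Euler classes takes over the role of his Vandermonde determinant, and the chain complex is now twisted by a line bundle. The new geometric ingredient is a relation between bundles of real projective spaces, Lemma \ref{central}, which realizes the differential of this complex with positive scalar curvature.

We make no claim about dimensions below $d_0(G)$, or about manifolds with spin universal cover.


\section{Positive homology of torus actions} \label{summary}

Here we state the homological results behind Theorem \ref{sylow}.

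Let $w$ be a real line bundle over a space $Y$. A {\em $w$-oriented manifold} in $Y$ is a closed manifold $M$ with a map $f : M \to Y$ and an orientation of $TM \oplus f^*w$. We write $\Omega_d(Y;w)$ for the resulting bordism group, and $\Omega_d^+(Y;w)$ for the subgroup represented by manifolds of positive scalar curvature. In terms of Thom spectra, $\Omega_d(Y;w) = \pi_d(\MSO \wedge Y^{w-1})$.

Throughout, $\HH_d(Y;w)$ and $\HH^d(Y;w)$ have coefficients in $\Z_{(2)}$, twisted by $w$. The spectrum $\MSO_{(2)}$ is a wedge of Eilenberg-MacLane spectra \cite{Wall}. Hence the fundamental class defines a surjection $\Omega_d(Y;w)_{(2)} \to \HH_d(Y;w)$.

\begin{defn}
Let $\HH_d^+(Y;w) \subset \HH_d(Y;w)$ be the image of $\Omega^+_d(Y;w)_{(2)}$. We call $(Y,w)$ {\em eventually positive} if $\HH_d^+(Y;w) = \HH_d(Y;w)$ for all large $d$.
\end{defn}

Suppose that finitely many eventually positive pairs map to $(Y,w)$, and that their images generate $\HH_d(Y;w)$ for all large $d$. Then $(Y,w)$ is eventually positive. We use this repeatedly, and we denote pullbacks of $w$ by $w$ again.

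\begin{thm} \label{torus}
Let a torus $T$ act smoothly with finite isotropy groups on a closed manifold $X$, and let $w$ be an equivariant real line bundle over $X$. Then the Borel construction $(X_{hT}, w)$ is eventually positive.
\end{thm}

\begin{cor} \label{group}
For every finite group $G$ and every real line bundle $w$ over $BG$, the pair $(BG,w)$ is eventually positive.
\end{cor}

\begin{proof}
Following Quillen \cite{Qu}, embed $G$ in a unitary group $U$ with maximal torus $T$ and put $X = U/G$. The map $X_{hT} \to X_{hU} \simeq BG$ is the flag bundle of a complex vector bundle. As an iterated complex projective bundle it is surjective on homology with any local coefficients. The pullback of $w$ comes from an equivariant line bundle over $X$, so Theorem \ref{torus} applies.
\end{proof}

The essential case of Theorem \ref{torus} is that of a constant, elementary abelian isotropy group. To describe it, let $S \subset \C$ be the circle group, $L$ its standard representation, $\Sb = S/\{\pm 1\}$, and $\xi = L^{\otimes 2}$ the standard representation of $\Sb$. The group $\Sb$ acts on
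\[
   Y := S(L^{\infty})/\{\pm 1\} = \RP^{\infty} ,
\]
where $S(-)$ denotes the unit sphere. A complex line bundle $\xi_i$ over a space $B$ determines a principal $\Sb$-bundle. Let $Y(\xi_i) \to B$ be the associated bundle with fibre $Y$. This is the space of square roots of $\xi_i$.

\begin{thm} \label{roots}
Let $\xi_1, \ldots, \xi_r$ be complex line bundles and $w$ a real line bundle over a closed manifold $B$. If $d \geq 2 \cdot 4^{r+1}(4^{r+1} + \dim B)$, then every class in
\[
   \HH_d \big( Y(\xi_1) \times_B \cdots \times_B Y(\xi_r) ; w \big)
\]
lies in $\HH^+_d$.
\end{thm}

The proof uses a fibrewise chain model for $Y(\xi_i)$. It has one generator $c_j$ in each degree $j \geq 0$, and the differential
\[
    c_{2n} \mapsto e \cdot c_{2n+1} - 2 \cdot c_{2n-1} \, , \qquad c_{2n-1} \mapsto 0 ,
\]
where $e$ is the Euler class of $\xi_i$ and $c_{-1} = 0$. The odd generators are bundles of real projective spaces. The even generators give rise to Toda brackets.

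We will realize all generators $c_j$ with $2k < j < 4k$, even and odd, by bundles with fibre $\RP^{2k-1}$. Using this for $k = \delta, 2\delta, 4\delta, \ldots$ leaves only the generators of degree at most $2\delta$ and those of degree $4\delta, 8\delta, \ldots$. These degrees are so sparse that, for suitable $\delta$, the $r$-fold tensor product of what is left vanishes near degree $d$.


\section{Outline of proof} \label{outline}

In this section we deduce Theorem \ref{torus} from Theorem \ref{roots}, which will be proved in Section \ref{proofroots}. The use of fixed point sets and Euler classes goes back to Quillen \cite{Qu} and Duflot \cite{Du}.

Let $X$ and $w$ be as in Theorem \ref{torus}. The manifold $X$ is a finite $T$-CW complex, and fixed point sets are subcomplexes \cite{Il}. A cell $T/H \times D^j$ contributes $\HH_{d-j}(BH;w)$ to $\HH_d(X_{hT};w)$. Hence there is an $n$ such that
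\begin{equation} \label{exponent}
    \HH_d(X_{hT};w) \text{ is finite and annihilated by } 2^n \text{ for all } d > \dim X .
\end{equation}
By the Serre spectral sequence of $X_{hT} \to BT$, the module $\HH^*(X_{hT};w)$ is finitely generated over the Noetherian ring $\HH^*(BT)$. We denote by $T[2]$ the subgroup of elements of order at most $2$.

\begin{lem} \label{elementary}
It suffices to prove Theorem \ref{torus} when all isotropy groups lie in $T[2]$.
\end{lem}

\begin{proof}
Let $\chi$ be a character of $T$. The sum of $n$ copies of $\chi^{\otimes 2}$ has Euler class $2^n c_1(\chi)^n$. By \eqref{exponent}, the cap product with this class vanishes in large degrees. The Gysin sequence shows that $X \times S(n\chi^{\otimes 2}) \to X$ is surjective on the homology of Borel constructions in large degrees. Repeat this for the members $\chi$ of a basis of the character group, choosing $n$ anew each time. All isotropy groups of the resulting manifold lie in $T[2]$.
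\end{proof}

From now on we assume that the isotropy groups lie in $T[2]$. Let $A$ be a maximal one.

\begin{defn}
A class in $\HH_*(X_{hT};w)$ is {\em inessential with respect to $A$} if it comes from a closed $T$-manifold $X' \to X$ in which $A$ has no fixed point.
\end{defn}

The next proposition says that the classes from $X^A$ and the inessential classes generate everything. It is important that a single $X'$ works in all large degrees.

\begin{prop} \label{decomp}
There is a complex representation $V$ of $T$ with $V^A = 0$ such that, for $X' = X \times S(V)$, the map
\[
    \HH_d\big((X^A)_{hT};w\big) \oplus \HH_d(X'_{hT};w) \to \HH_d(X_{hT};w)
\]
is surjective for all large $d$.
\end{prop}

\begin{proof}
An isotropy group $H \neq A$ does not contain $A$. Choose a character $\chi_H$ of $T$ which is trivial on $H$ and nontrivial on $A$. Let $V_0$ be the sum of the $\chi_H$ and let $e = \prod_H c_1(\chi_H)$ be its Euler class. Put $M^* = \HH^*(X_{hT};w)$.

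The class $e$ annihilates the cohomology of each cell of $X$ outside $X^A$. Hence the kernel of the restriction to $X^A$ lies in the submodule $\Gamma \subset M^*$ of elements annihilated by a power of $e$. As $M^*$ is Noetherian, $e^c\, \Gamma = 0$ for some $c \geq 1$. If $e^c y \in \Gamma$, then $y \in \Gamma$ and so $e^c y = 0$. Thus $\Gamma \cap e^c M^* = 0$.

Let $V$ be the sum of $c$ copies of $V_0$. By the Gysin sequence, $e^c M^*$ is the kernel of the pullback to $X'$. Therefore
\[
   M^* \to \HH^*\big((X^A)_{hT};w\big) \oplus \HH^*(X'_{hT};w)
\]
is injective. For large $d$, by \eqref{exponent}, we have $\HH^{d+1} = \Hom(\HH_d, \Q/\Z)$ for all three spaces. Dualizing gives the claim.
\end{proof}

Since $A$ is maximal, it is the isotropy group of every point of $X^A$.

\begin{prop} \label{constant}
Assume that all points of $X$ have the same isotropy group $A \subset T[2]$. Then $(X_{hT},w)$ is eventually positive.
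\end{prop}

\begin{proof}
We may assume that $X$ is connected, so that $A$ acts on the fibres of $w$ by a single character.

Suppose first that this character is trivial. Write $T = S^r \times T'$, a product of $r$ circles and a torus, in such a way that $A = \{\pm 1\}^r$. Then $B = X/T$ is a closed manifold, $w$ descends to $B$, and $X/T' \to B$ is a principal $\Sb^{\,r}$-bundle. If $\xi_1, \ldots, \xi_r$ are the associated line bundles, then
\[
    X_{hT} \simeq (X/T') \times_{S^r} S(L^{\infty})^r = Y(\xi_1) \times_B \cdots \times_B Y(\xi_r) ,
\]
and Theorem \ref{roots} applies.

Now suppose that some $z \in A$ acts on $w$ by $-1$. The torus acts on the double cover $\widetilde X = S(w)$ with constant isotropy group. The projection $\widetilde X \to X$ and the multiplication $T \times \langle z \rangle \to T$ induce a map
\[
   \widetilde X_{hT} \times B\Z/2 \to X_{hT} ,
\]
under which $w$ pulls back to the tautological line bundle $\sigma$ over $B\Z/2$. This is a map over $B\Z/2$ and an equivalence on the fibres, hence an equivalence. Consequently $\Omega_d(X_{hT};w)$ is the unoriented bordism group
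\[
    \NN_d(\widetilde X_{hT}) \cong \bigoplus_i \NN_i \otimes \HH_{d-i}(\widetilde X_{hT}; \F_2) .
\]
Here the isomorphism is defined by any choice of manifolds representing a homology basis, see \cite{CF}.

The summands with $i > 0$ are represented by manifolds of positive scalar curvature, because Dold's generators \cite{Do} of $\NN_*$ are. For $i = 0$ we apply the first case to $\widetilde X \times \RP^1$, with trivial action on $\RP^1$ and with the line bundle $\sigma$. Reduction modulo $2$ and projection give an isomorphism
\[
   \HH_d(\widetilde X_{hT} \times \RP^1 ; \sigma) \cong \HH_d(\widetilde X_{hT}; \F_2) .
\]
So for large $d$ the group on the right has a basis represented by manifolds of positive scalar curvature. Thus $\Omega_d(X_{hT};w) = \Omega^+_d(X_{hT};w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
After Lemma \ref{elementary} we use induction on the number of subgroups of $T[2]$ that have a fixed point in $X$, starting with $X = \emptyset$. This number is smaller for the manifold $X'$ of Proposition \ref{decomp}. Hence $X'_{hT}$ is eventually positive, and so is $(X^A)_{hT}$ by Proposition \ref{constant}. Proposition \ref{decomp} completes the induction.
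\end{proof}


\section{Preliminaries on positive maps} \label{prelim}

Transfer maps of bundles with positively curved fibres were brought into the subject by Stolz \cite{St92}. We need to use several of them at once.

We work with spectra parametrized by a base space $B$, see \cite{MS}. Smash products and cofibres are formed fibrewise, and $R_B$ denotes the total spectrum, or homotopy colimit, of a parametrized spectrum $R$. For a fibration $Z \to B$ with a virtual vector bundle $\gamma$ over $Z$, let $Z^{\gamma}$ be the fibrewise Thom spectrum. The homotopy groups of $(Z^\gamma)_B$ are the bordism groups of manifolds in $Z$ with stable normal bundle induced from $\gamma$. For example, $\MSO \wedge Z_+$ is the fibrewise Thom spectrum of the universal bundle over $\BSO \times Z$.

\begin{defn} \label{posmap}
A map $f : D^{\alpha} \to Z^{\gamma}$ of fibrewise Thom spectra over $B$ is {\em positive} if it is a composition
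\[
    D^{\alpha} \to E^{\alpha - T_v} \to Z^{\gamma}
\]
of the following kind. The first map is the Pontryagin-Thom collapse of a bundle $E \to D$ with vertical tangent bundle $T_v$. Over each component of $D$ the fibre is a closed Riemannian manifold of positive scalar curvature, and the structure group is a compact group of isometries. The second map is induced by a bundle map over $B$.
\end{defn}

A wedge of positive maps with the same target is positive. Positivity is also preserved by pullback and by smash product with a fibrewise Thom spectrum. We write $Cf$ for the cofibre of $f$.

The following proposition extends to fibre bundles the constructions of F\"uhring \cite{Fu} and Hanke \cite{Ha21} for Baas-Sullivan singularities. The logarithmic cutoff in its proof is borrowed from Cheeger and Gromov \cite{CG}.

\begin{prop} \label{glue}
Let $Z_0^{\gamma_0}, \ldots, Z_r^{\gamma_r}$ be fibrewise Thom spectra over $B$, and let $f_i : D_i^{\alpha_i} \to Z_i^{\gamma_i}$ be positive maps for $1 \leq i \leq r$. Then every element in the kernel of
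\[
   \pi_d \big( Z_0^{\gamma_0} \wedge Z_1^{\gamma_1} \wedge \cdots \wedge Z_r^{\gamma_r} \big)_B \to \pi_d \big( Z_0^{\gamma_0} \wedge Cf_1 \wedge \cdots \wedge Cf_r \big)_B
\]
is represented by a manifold of positive scalar curvature.
\end{prop}

\begin{proof}
Let $E_i \to D_i$ be the bundle that defines $f_i$. For $I \subset \{1, \ldots, r\}$ let $Z_I$ be the fibre product over $B$ of the $D_i$ with $i \in I$ and the remaining $Z_i$. The Thom spectra of the $Z_I$ form a cube, and the spectrum on the right is its total cofibre. Let $x$ lie in the kernel.

We first apply transversality, as for manifolds with singularities or corners \cite{Ba, La}. By compactness we may work with finite dimensional smooth approximations, over which the virtual bundles are represented by vector bundles and the $E_i$ are fibrewise embedded in Euclidean spaces. Since the $f_i$ act on different smash factors, we obtain a strictly commutative cube of Thom spaces.

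Intersect a large ball with an orthant $\R^q \times [0,\infty)^r$, and let $\Delta_I$ be the face on which the coordinates in $I$ vanish. A null homotopy of $x$ in the total cofibre consists of compatible maps from the $\Delta_I$ to the Thom spaces of the $Z_I$. The spherical part of the boundary of $\Delta_\emptyset$ carries a representative of $x$, supported away from the other faces. We make these maps transverse to the zero sections by downward induction on $|I|$. A transverse map remains transverse after composition with $f_j$, and the preimage of the zero section is then replaced by the pullback of $E_j$. So at each step transversality already holds on the boundary.

We obtain compact manifolds with corners $N_I \to Z_I$ with faces $\partial_j N_I$, $j \notin I$. For $J$ disjoint from $I$, the intersection $\partial_J N_I$ of the faces with $j \in J$ is the fibre product over $N_{I \cup J}$ of the bundles $E_j$, $j \in J$. These identifications are compatible with each other. The manifold $N_{\emptyset}$ has one further boundary part, disjoint from the faces, and it represents $x$.

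Next we choose compatible collars and, again by downward induction, a metric $g_I$ on $N_I$ and connections on the bundles $E_i \to N_I$, $i \in I$. We require two things near $\partial_J N_I$.
\begin{itemize}
\item The connections are pulled back from $N_{I \cup J}$.
\item The metric $g_I$ is the sum of a flat metric on the collar and of the submersion metric on $\partial_J N_I$ determined by $g_{I \cup J}$, the connections and the fibre metrics.
\end{itemize}
These prescriptions agree on overlaps, so they extend over $N_I$ by a partition of unity. We parametrize the collar of $\partial_j N_\emptyset$ on which they hold by $u_j \in [0,3)$.

Let $\varphi : [0,3) \to [0,2]$ be smooth with $\varphi(0) = 2$, $\varphi' < 0$ on $[0,1)$, and $\varphi = 0$ on $[1,3)$. Extend $\varphi(u_j)$ by zero outside the collar. Then
\[
   M = \Big\{ \sum_j \varphi(u_j) = 1 \Big\} \subset N_{\emptyset}
\]
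is a closed hypersurface. It represents $x$, the required bordism being $\{\sum_j \varphi(u_j) \leq 1\}$.

Choose a smooth $\rho : [0,3) \to [0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,3)$. For $0 < \varepsilon < 1$, rescale lengths along the fibres of $E_j$ in the $j$-th collar by $h_j = \varepsilon^{\rho(u_j)}$. Near a point of $M$, let $J$ be the set of collars containing the point. There $M$ is the fibre product of the $E_j$, $j \in J$, over a hypersurface in $N_J \times [0,3)^J$. The projection is a Riemannian submersion to a metric that does not depend on $\varepsilon$, and the $h_j$ are functions on the base.

We apply O'Neill's formula \cite[(9.37)]{Be}. The fibres $F_j$ contribute $\sum_j h_j^{-2} \scal_{F_j}$. The scalar curvature of the base is bounded, and so is the curvature term of the connections because $h_j \leq 1$. The remaining terms are linear in the $\Delta \log h_j$ or quadratic in the $d \log h_j$. At each point of $M$ we have $u_j < 1$, hence $h_j = \varepsilon$, for some $j$. By compactness there are constants $a, b > 0$ with
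\[
   \scal_M \geq a \, \varepsilon^{-2} - b \, \big(1 + (\log \varepsilon)^2 \big) .
\]
This is positive for small $\varepsilon$.
\end{proof}

The next lemma disposes of the coefficients of $\MSO$. It is a form of the homology principle of Jung and Stolz, compare \cite{RS, Fu}. From now on all spectra are localized at $2$, and $\pi : \MSO \to \HZ$ is the Thom class.

\begin{lem} \label{wall}
There are a positive map $g : P_0 \to \MSO$ over a point and maps $\iota : \HZ \to \MSO$ and $h : \MSO \to P_0$ with
\[
   \pi \iota = \id \qquad \text{and} \qquad \id - \iota \pi = g h .
\]
\end{lem}

\begin{proof}
The section $\iota$ exists by Wall's splitting of $\MSO$. For each $n > 0$ choose a basis of $\Omega^{SO}_n$ modulo torsion. By \cite{GL} its members are represented by manifolds $F$ of positive scalar curvature. Multiplication by $F$ is a positive map $\Sigma^n \MSO \to \MSO$.

The torsion of $\Omega^{SO}_n$ is an $\F_2$-vector space with the following spanning set \cite{Wall}. Take a product of complex projective spaces, orientable Dold manifolds, and $s \geq 1$ mapping tori of orientation reversing isometric involutions of such Dold manifolds. Map it to $(S^1)^s$ and then, by multiplication, to $S^1$, and let $F$ be the fibre.

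The Dold manifolds in question have positive scalar curvature. So $F$ has positive scalar curvature, being locally the Riemannian product of such a manifold with a flat one. The monodromy over $S^1$ is an orientation reversing isometric involution of $F$. The Thom spectrum of the reduced M\"obius bundle over $S^1$ is the Moore spectrum $M(2)$. Hence this bundle defines a positive map $\Sigma^n \MSO \wedge M(2) \to \MSO$ which takes the bottom cell to $[F]$. We choose such maps for a basis of the torsion.

Let $g$ be the wedge of all these maps. Precomposing each with $\iota$ gives a map $g' : I \to \MSO$ that factors through $g$, where $I$ is a wedge of spectra $\Sigma^n \HZ$ and $\Sigma^n \HZ \wedge M(2)$ with $n > 0$. The map $(\iota, g') : \HZ \vee I \to \MSO$ is bijective on homotopy groups, and $\pi g' = 0$ by connectivity. Hence $\id - \iota\pi$ factors through $g'$.
\end{proof}

\begin{cor} \label{kernel}
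For any space $Z$ with a real line bundle $w$, the kernel of $\Omega_d(Z;w)_{(2)} \to \HH_d(Z;w)$ is contained in $\Omega_d^+(Z;w)_{(2)}$.
\end{cor}

\begin{proof}
By Lemma \ref{wall} an element of the kernel lies in the image of $g \wedge \id$ on $P_0 \wedge Z^{w-1}$. Apply Proposition \ref{glue} with $r = 1$ and $B$ a point.
\end{proof}


\section{Calculations with bundles of real projective spaces} \label{compute}

In this section spectra are parametrized by $B\Sb$. In other words, they are spectra with an action of $\Sb$ in the Borel sense, and $[-,-]$ denotes homotopy classes of such maps. Let $\kappa : S^0 \to S^{\xi}$ be the inclusion of the origin. If $R$ is a module over $\MSO$ or $\HZ$, the Thom isomorphism identifies $[S^{n\xi - 1}, R]$ with $[S^{2n-1}, R]$. Under this identification, precomposition with $\kappa$ becomes multiplication by the Euler class $e(\xi)$.

We first realize the chain model of Section \ref{summary} by a spectrum. Let $C$ be the cofibre of
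\[
    \bigvee_{n \geq 0} S^{n\xi - 1} \to \bigvee_{n \geq 1} S^{n \xi - 1} .
\]
Here the $n$-th summand maps to the $(n+1)$-st summand by $\kappa$ and, if $n \geq 1$, to the $n$-th summand by $-2$. The $n$-th summand on the right gives a cell $c_{2n-1}$ of $C$, and the $n$-th summand on the left gives a cell $c_{2n}$. A map from $C$ to $R$ is therefore given by classes $x_n \in [S^{n\xi-1}, R]$, $n \geq 1$, together with homotopies
\[
    \kappa^* x_{n+1} \simeq 2 x_n \qquad (n \geq 0, \; x_0 := 0) .
\]
After forgetting the action, $\kappa$ is null homotopic. So $C$ has the homology of $\RP^\infty$, with generators $c_0$ and $c_{2n-1}$. The cells $c_0$ and $c_1$ form the suspension spectrum of $S(\xi)_+$.

Let $y_n \in [S^{n\xi - 1}, \HZ \wedge Y_+]$ be the fibrewise fundamental class of the submanifold $S(nL)/\{\pm 1\} = \RP^{2n-1}$ of $Y$.

\begin{lem} \label{homology}
For $n \geq 1$ the class $y_{n+1}$ is the unique solution of $\kappa^* y_{n+1} = 2 y_n$.
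\end{lem}

\begin{proof}
The Borel construction of $\RP^{2n+1}$ is $\CP^n$. On it we have $e(\xi) = 2 c_1(L)$, and $c_1(L)$ is Poincar\'e dual to the Borel construction of $\RP^{2n-1}$. This proves the equation.

The cofibre of $\kappa : S^{n\xi-1} \to S^{(n+1)\xi-1}$ is $S(\xi)_+ \wedge S^{n\xi}$, and $S(\xi)$ is a free orbit. Hence the kernel of $\kappa^*$ is a quotient of $\HH_{2n}(\RP^\infty) = 0$.
\end{proof}

Fix $k \geq 2$. Let $\Gr_k$ be the Grassmannian of unoriented real $2k$-planes in $L^{\infty}$, and let $\nu$ be its tautological bundle. The element $-1 \in S$ acts trivially on $\Gr_k$, on the real projective bundle $\R{\rm P}(\nu)$, and on $\det \nu$. So $\Sb$ acts on all three, and there is an equivariant map $\R{\rm P}(\nu) \to Y$.

Let $\ell$ be the tautological line bundle over $\R{\rm P}(\nu)$. Then $T_v \oplus \R \cong \Hom(\ell, \nu)$. Since $\nu$ has even rank, this gives $\det T_v \cong \det \nu$. Thus, for $\alpha = \det \nu + (2k-2)$, the virtual bundle $\alpha - T_v$ is oriented and of rank zero. We obtain a positive map
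\[
    \tau_k : P_k := \MSO \wedge \Gr_k^{\alpha} \to \MSO \wedge Y_+
\]
with fibre $\RP^{2k-1}$.

Let $F$ be a closed $\Sb$-manifold. Let $\nu$ be a real $S$-equivariant bundle of rank $2k$ over $F$ that embeds in $F \times L^\infty$, and choose an orientation of $TF \oplus \nu$. The classifying map $F \to \Gr_k$ is unique up to equivariant homotopy, and the Pontryagin-Thom construction gives a class
\[
    [F, \nu] \in [S^{\dim F + 2k - 1}, P_k] .
\]
Its image under $\tau_k$ is the class of $\R{\rm P}(\nu) \to Y$. It changes sign when the orientation is reversed. The product $e(\xi) \cdot [F,\nu]$ is represented by the zero set of any equivariant map $F \to \xi$ that is transverse to zero.

The following relation is the heart of the paper. It uses that $\nu$ is only a real bundle.

\begin{lem} \label{central}
There are classes $x_n \in [S^{n\xi-1}, P_k]$, $k \leq n \leq 2k$, such that
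\[
   \kappa^* x_{n+1} = 2 x_n \quad (k \leq n < 2k) \qquad \text{and} \qquad \pi \tau_k x_n = y_n \quad (k \leq n \leq 2k) .
\]
\end{lem}

\begin{proof}
Let $K$ be the complex projective line of $L \oplus \overline L$, and let $H$ be the dual of its tautological bundle. Then $K$ is an $\Sb$-manifold, and the affine coordinate $z = u/v$ of $[u:v]$ takes values in $\xi$. The fibre of $H$ is $L$ over $z = 0$ and $\overline L$ over $z = \infty$. As a real bundle, $H$ embeds in $L \oplus \overline L \cong 2L$. For $0 \leq j \leq k$ set
\[
    x_{k+j} := \big[ K^j , \; H_1 \oplus \cdots \oplus H_j \oplus (k-j) L \big] ,
\]
where $H_i$ is pulled back from the $i$-th factor and all orientations are the complex ones.

Let $j < k$. On the last factor of $K^{j+1}$ consider the smooth equivariant map
\[
    K \to \xi \, , \qquad z \mapsto \frac{z}{1 + |z|^2} .
\]
It vanishes transversally at $z = 0$, with sign $+1$. In the coordinate $z' = 1/z$ it equals $\overline{z'}/(1+|z'|^2)$, so it vanishes transversally at $z = \infty$ with sign $-1$. There are no other zeros. With $\nu' = H_1 \oplus \cdots \oplus H_j \oplus (k-j-1)L$ we get
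\[
    e(\xi) \cdot x_{k+j+1} = [K^j, \nu' \oplus L] - [K^j, \nu' \oplus \overline L] .
\]
The representations $L$ and $\overline L$ are isomorphic over $\R$ by a map that reverses the orientation. Hence $[K^j, \nu' \oplus \overline L] = - [K^j, \nu' \oplus L] = -x_{k+j}$, which proves the first equation.

We have $\pi\tau_k x_k = y_k$ by definition. The second equation follows by induction on $n$ from the first one and Lemma \ref{homology}.
\end{proof}

Let $W_k \subset C$ be the subcomplex formed by the cells $c_j$ with $2k < j < 4k$. For an integer $\delta \geq 2$ the subcomplexes $W_\delta, W_{2\delta}, W_{4\delta}, \ldots$ have no cells in common. Let $W$ be their wedge and put $Q_\delta = C/W$. Then
\begin{equation} \label{cells}
   \text{each cell of } Q_\delta \text{ has dimension at most } 2\delta \text{ or equal to } 2\delta \cdot 2^j \text{ with } j \geq 1 .
\end{equation}

\begin{prop} \label{model}
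For each $\delta \geq 2$ there are a map $s : C \to \HZ \wedge Y_+$ inducing an equivalence $\HZ \wedge C \simeq \HZ \wedge Y_+$, a positive map $f$ with target $\MSO \wedge Y_+$, and a homotopy commutative diagram
\[
   \xymatrix{ C \ar[r]^-{\iota s} \ar[d] & \MSO \wedge Y_+ \ar[d] \\ Q_\delta \ar[r] & Cf . }
\]
\end{prop}

\begin{proof}
By Lemma \ref{central} the classes $x_n$, $k < n \leq 2k$, extend to a map $\omega_k : W_k \to P_k$. For $k = \delta, 2\delta, 4\delta, \ldots$ we define $s$ on $W_k$ as $\pi \tau_k \omega_k$.

On the cells $c_0, c_1$ we use the inclusion $S(\xi) = \RP^1 \subset Y$, with the sign chosen so that $c_1$ is mapped by $y_1$. Each remaining odd cell $c_{2n-1}$ is mapped by $y_n$. Now $s$ is given by $y_n$ on every odd cell, so it extends over the remaining even cells by Lemma \ref{homology}. After forgetting the action, $s$ takes the generators $c_0$ and $c_{2n-1}$ to generators of the homology of $\RP^\infty$. Hence it induces an equivalence.

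Let $f$ be the wedge of the maps $\tau_k$, $k = \delta, 2\delta, \ldots$, and of $g \wedge \id : P_0 \wedge Y_+ \to \MSO \wedge Y_+$. By Lemma \ref{wall} we have
\[
    \iota s|_{W_k} = \iota \pi \tau_k \omega_k = \tau_k \omega_k - (g \wedge \id)(h \wedge \id) \tau_k \omega_k .
\]
So $\iota s|_W$ factors through $f$, and the diagram follows.
\end{proof}


\section{Proof of Theorem \ref{roots}} \label{proofroots}

Let $d \geq 2 \cdot 4^{r+1}(4^{r+1} + \dim B)$. We begin with the choice of $\delta$. For a spectrum $R$ over $B\Sb$, let $R_i$ be its pullback to $B$ along the classifying map of $\xi_i$.

\begin{lem} \label{sparse}
There is a $\delta \geq 2$ such that, with $Q = Q_\delta$,
\[
    \HH_d \big( (S^{w-1} \wedge Q_1 \wedge \cdots \wedge Q_r)_B \big) = 0 .
\]
\end{lem}

\begin{proof}
Put $m_0 = (2^{r+1} - 1) \, 2^{r+1}$ and $\mu = m_0 + r + 2 \leq 4^{r+1}$. The open interval with endpoints $d/(2\mu)$ and $d/(2\mu - 2)$ has length greater than one, so it contains an integer $\delta$. This satisfies $\delta \geq 2$, $\delta \geq \dim B$, and
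\[
    m_0 + r + 1 < \frac{d}{2\delta} < m_0 + r + 2 .
\]
Suppose that the homology group is nonzero. By \eqref{cells} and the Serre spectral sequence there is an integer $m \geq 0$, which is a sum of at most $r$ powers of $2$, such that
\[
    2 \delta m \leq d \leq 2\delta m + 2 \delta r + \dim B \leq 2\delta (m + r + 1) .
\]
It follows that $m_0 < m \leq m_0 + r + 1 < m_0 + 2^{r+1}$. So the binary expansion of $m$ contains the $r+1$ ones of $m_0$. But a sum of at most $r$ powers of $2$ has at most $r$ ones in its binary expansion, a contradiction.
\end{proof}

We apply Proposition \ref{model} with this $\delta$ and pull back along each $\xi_i$. Write $Y_i = Y(\xi_i)$. The maps $s_i$ induce fibrewise homology equivalences, and hence an isomorphism
\[
    \HH_d\big( (S^{w-1} \wedge C_1 \wedge \cdots \wedge C_r)_B \big) \cong \HH_d ( Y_1 \times_B \cdots \times_B Y_r ; w) .
\]
Let $x$ be an element of this group. In the commutative diagram
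\[
\xymatrix{
  \pi_d \big(\HZ \wedge S^{w-1} \wedge \bigwedge_i C_i \big)_B \ar[r] \ar[d] &
  \pi_d \big(\MSO \wedge S^{w-1} \wedge \bigwedge_i (\MSO \wedge Y_{i+}) \big)_B \ar[d] \\
  \pi_d \big(\HZ \wedge S^{w-1} \wedge \bigwedge_i Q_i \big)_B \ar[r] &
  \pi_d \big(\MSO \wedge S^{w-1} \wedge \bigwedge_i Cf_i \big)_B
}
\]
the upper map is induced by $\iota$ and the maps $\iota s_i$. The lower left group vanishes by Lemma \ref{sparse}. So the image $\widetilde x$ of $x$ in the upper right group lies in the kernel of the right vertical map. By Proposition \ref{glue}, applied before localization, an odd multiple of $\widetilde x$ is represented by a manifold $M$ of positive scalar curvature.

The manifold $M$ maps to $Y_1 \times_B \cdots \times_B Y_r$, and its stable normal bundle is the sum of $w - 1$ and $r+1$ oriented bundles. In particular $M$ is $w$-oriented. Its fundamental class is obtained by applying $\pi$ to the $r+1$ factors $\MSO$ and multiplying. Since $\pi\iota = \id$, the result is the same odd multiple of $x$. Hence $x \in \HH_d^+$.

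This proves Theorem \ref{roots}, and with it Theorem \ref{torus} and Corollary \ref{group}. \qed


\section{The Gromov-Lawson-Rosenberg conjecture for finite $2$-groups} \label{psc}

Let $M$ be a closed totally non-spin manifold of dimension $d \geq 5$ with fundamental group $G$. Its orientation character defines a line bundle $w$ over $BG$, and the classifying map of the universal cover defines a class $[M] \in \Omega_d(BG;w)$. The map from $M$ to $BG \times_{B\Z/2} B{\rm O}$ given by this classifying map and the stable tangent bundle is $2$-connected. Therefore the bordism theorem for positive scalar curvature \cite{GL, RS, EF} takes the following form: $M$ admits a metric of positive scalar curvature if and only if $[M] \in \Omega^+_d(BG;w)$.

\begin{proof}[Proof of Theorem \ref{sylow}]
Metrics of positive scalar curvature lift to coverings, which gives one implication.

For the other, note that there are only finitely many $w$ up to isomorphism. By Corollaries \ref{group} and \ref{kernel} there is a number $d_1(G) \geq 5$ such that the finitely generated group
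\[
    O_d := \Omega_d(BG;w) / \Omega^+_d(BG;w)
\]
vanishes after localization at $2$, for all $w$ and all $d \geq d_1(G)$. So $O_d$ is finite of odd order.

We now argue as in \cite{KS}. Let $p$ be an odd prime and $G_p \subset G$ a Sylow $p$-subgroup. Let $\theta$ be the transfer to $BG_p$ followed by the map back to $BG$. It is induced by a stable self map of $BG^{w-1}$ which acts on homology by multiplication with the index $[G : G_p]$. Hence $\theta$ is an automorphism of $\Omega_d(BG;w)_{(p)}$. It preserves $\Omega^+_d$, so it induces a surjection, and thus an automorphism, of the finite group $(O_d)_{(p)}$.

The class $\theta [M]$ is represented by the covering of $M$ associated with $G_p$. This covering has positive scalar curvature, by assumption if $p$ divides $|G|$ and by \cite{GL} otherwise. So $[M]$ vanishes in $(O_d)_{(p)}$ for all odd $p$. Therefore $[M] \in \Omega_d^+(BG;w)$, and the bordism theorem applies.
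\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a $2$-group the statement follows at once from Theorem \ref{sylow} and \cite{GL}.

In general we use \cite[Theorem 1.1]{Ha21}. It says that a closed connected non-spin manifold of dimension at least five with abelian fundamental group of odd order admits a metric of positive scalar curvature, provided that it is $p$-atoral for all primes $p$ dividing this order. As noted in \cite[Section 1]{Ha21}, the last condition holds whenever the fundamental group is generated by fewer elements than the dimension.

Choose $d_0(G) \geq d_1(G)$ larger than the ranks of all Sylow subgroups of odd order. The associated coverings of $M$ are not spin, so they admit metrics of positive scalar curvature. Theorem \ref{sylow} finishes the proof.
\end{proof}

The bound in Theorem \ref{roots} is explicit. We have no formula for $d_0(G)$, because the exponent $c$ in Proposition \ref{decomp} comes from a Noetherian argument. The method does not extend as it stands to spin manifolds: Lemma \ref{central} rests on an orientation reversing isomorphism between $L$ and $\overline L$, and Lemma \ref{wall} on the splitting of $\MSO$ at the prime $2$.

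\end{document}
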